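\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\id}{Id}

\begin{document}

\title[Blow-up with almost constant density]{Self-similar blow-up with almost constant density for the full compressible Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the full compressible Navier--Stokes system in $\R^3$ with constant viscosity and heat conduction coefficients, no external force, and a pressure of the form $\pi_0(\rho)+\theta\pi_1(\rho)$. We show that smooth solutions may break down in finite time while their density remains almost constant. The bulk viscosity is taken large, and $\pi_1$ either grows exponentially, as in Becker's equation of state for dense gases, or is a large power of the density. For $\pi_0=0$, we construct a smooth backward self-similar solution with Leray's scaling, which is the scaling of the critical Besov theory. For any $\pi_0$, we then obtain smooth compactly supported perturbations of a constant state that blow up with this profile. The velocity grows like $(T-t)^{-1/2}$ and the temperature like $(T-t)^{-1}$, and neither vacuum nor concentration of mass occurs.
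\end{abstract}

\maketitle

\section{Introduction}

The density $\rho>0$, velocity $u$ and temperature $\theta\ge0$ of a viscous heat conducting fluid filling $\R^3$ obey
\begin{equation}\label{CNS}
\left\{\begin{aligned}
&\partial_t\rho+\dive(\rho u)=0,\\
&\partial_t(\rho u)+\dive(\rho u\otimes u)+\nabla P=\dive\tau,\\
&\partial_t\Big[\rho\Big(\frac{|u|^2}2+e\Big)\Big]
+\dive\Big[u\Big(\rho\Big(\frac{|u|^2}2+e\Big)+P\Big)\Big]=\dive(\tau u)+k\Delta\theta,
\end{aligned}\right.
\end{equation}
where $\tau:=\lambda\dive u\,\id+\mu(\nabla u+{}^t\nabla u)$. Here $\mu>0$, $\lambda\ge0$ and $k>0$ are \emph{constants}, and we put $\nu:=\lambda+2\mu$. The pressure and the internal energy are
\[
P=\pi_0(\rho)+\theta\pi_1(\rho),\qquad e=C_v\theta+e_0(\rho),\qquad \rho^2e_0'(\rho)=\pi_0(\rho),
\]
with $\pi_0$ and $\pi_1>0$ smooth on $(0,\infty)$, so that Gibbs' relation holds. A change of units reduces matters to $C_v=k=1$, which we assume throughout. For smooth solutions, the last equation of \eqref{CNS} then amounts to
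\begin{equation}\label{temp}
\rho(\partial_t\theta+u\cdot\nabla\theta)-\Delta\theta=\tau:\nabla u-\theta\pi_1(\rho)\dive u .
\end{equation}

We deal with fluids that are stiff at high density, in one of the following two senses:
\begin{itemize}
\item[(H1)] $\pi_1'(\rho)/\pi_1(\rho)=b+O(1/\rho)$ as $\rho\to\infty$, for some $b>0$;
\item[(H2)] $\pi_1(\rho)=A\rho^\gamma$, with $A>0$ and $\gamma\ge\log\nu$.
\end{itemize}
A classical example of (H1) is Becker's law for dense gases \cite{becker}, in which $\pi_1(\rho)$ is a multiple of $\rho(1+b\rho e^{b\rho})$.

\subsection{Aim of the paper}

If $\pi_0=0$, then \eqref{CNS} is invariant under
\begin{equation}\label{scaling}
(\rho,u,\theta)(t,x)\longmapsto(\rho,\Lambda u,\Lambda^2\theta)(\Lambda^2t,\Lambda x),\qquad\Lambda>0,
\end{equation}
and in general $\pi_0$ contributes lower order terms. After the work of Nash \cite{nash} on smooth data, this invariance led Danchin \cite{danchin1}, and then Chikami and Danchin \cite{CD}, to solve the Cauchy problem locally in time in the critical space
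\[
(\rho_0-\rho^*,u_0,\theta_0)\in\dot B^{\frac3p}_{p,1}\times\dot B^{\frac3p-1}_{p,1}\times\dot B^{\frac3p-2}_{p,1},
\]
where $\rho^*>0$ is a constant. The result of \cite{CD} holds for $1<p<3$, any smooth $\pi_1$, and large data with density bounded away from zero. We ask here whether such solutions can break down in the manner that \eqref{scaling} suggests: the velocity and the temperature concentrate, while the density keeps its size.

For incompressible fluids, self-similar singularities with this scaling were proposed by Leray \cite{leray}, and excluded by Ne\v cas, R\r u\v zi\v cka and \v Sver\'ak \cite{NRS} and by Tsai \cite{tsai}. For the heat conducting ideal gas, Germain, Iwabuchi and L\'eger \cite{GIL} excluded radial ones under a smallness or a finite energy condition, and their numerical experiments suggest that these conditions are superfluous.

The singularities that are known for compressible viscous fluids are of another nature. Those of Xin \cite{xin} require vacuum in the data. Those of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} (see also \cite{BCG,CGSS}), which Gu and Huang \cite{GH} recently extended to the full system, are implosions. They follow a solution of the Euler equations, dissipation is a perturbation, and the density tends to infinity. For barotropic flows with $\lambda<7\mu$, an unbounded density is in fact necessary for blow-up \cite{SWZ1}. The continuation criteria for the three-dimensional heat conducting gas involve the temperature or the velocity in addition to the density \cite{FWZ,HL,SWZ2}. To our knowledge, it was not known, for any equation of state, whether a smooth solution of \eqref{CNS} can blow up with $\rho$ and $1/\rho$ bounded.

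We prove that it can, and that it does so through an exact self-similar solution of Leray's type. We work with a large bulk viscosity, a regime which for barotropic fluids has been a source of global existence results \cite{DM}.

\subsection{Notation}

We write $\langle y\rangle:=(1+|y|^2)^{1/2}$, $f^+:=\max(f,0)$ and $\cL:=\mu\Delta+(\lambda+\mu)\nabla\dive$. The tensor of all derivatives of order $i$ is denoted by $\nabla^i$. We set
\[
\delta:=1/\nu,\qquad L:=\log\nu,\qquad \ell:=\log L .
\]
In the construction of the profile, $\nu$ is large and $o(1)$ refers to the limit $\nu\to\infty$. The symbols $C$, $c$, $O(\cdot)$ and $o(1)$ are then uniform in all parameters, except $\mu$ and, in case (H1), the function $\pi_1$. From the last step of Subsection \ref{s:fixed} on, $\nu$ is fixed and constants may depend on it.

\subsection{Self-similar coordinates}

Let $\pi_0=0$. We look for solutions on $(-\infty,T)\times\R^3$ of the form
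\begin{equation}\label{ansatz}
\rho=\bar\rho(y),\qquad u=\frac{\bar u(y)}{\sqrt{T-t}},\qquad\theta=\frac{\bar\theta(y)}{T-t},\qquad y:=\frac x{\sqrt{T-t}},
\end{equation}
with a radial profile. Let $\rho_c$ be the density at the origin and let $\eps>0$ be a normalizing constant. We write
\[
\bar\rho=\rho_ce^{-\eps Y(r)},\qquad\bar u=\frac{\eps}{\sqrt{\rho_c}}\,U(r)\frac y{|y|},\qquad\bar\theta=\frac{\eps^2}{\rho_c}\,\Theta(r),\qquad r:=\sqrt{\rho_c}\,|y|,
\]
and we put
\begin{gather*}
\alpha:=\frac{\delta\eps\,\pi_1(\rho_c)}{\rho_c},\qquad\varpi(Y):=\frac{\pi_1(\rho_ce^{-\eps Y})}{\pi_1(\rho_c)},\\
R:=e^{-\eps Y},\qquad V:=\frac r2+\eps U,\qquad M:=RV.
\end{gather*}
We define $D(r)$ and the rescaled effective viscous flux $F(r)$ by
\[
\dive u=\frac{\eps D}{T-t},\qquad\nu\dive u-P=\frac{\eps F}{T-t}\cdot
\]
For radial fields, $\dive\tau=\nu\nabla\dive u$. Hence \eqref{CNS} becomes
\begin{gather}
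VY'=D,\qquad(r^2U)'=r^2D,\label{kin}\\
D=\alpha\Theta\varpi(Y)+\delta F,\label{state}\\
F'=MU'+\tfrac12RU,\qquad\Theta''+\tfrac2r\Theta'=M\Theta'+R\Theta-S,\label{dyn}
\end{gather}
where $S$, which comes from the right-hand side of \eqref{temp}, is given by
\[
S:=\Big(F-8\mu\frac Ur\Big)D+12\mu\frac{U^2}{r^2}\cdot
\]
Let $p:=-F(0)$. Since $V(0)=0$, a smooth profile has $D(0)=0$, so that
\begin{equation}\label{origin}
Y(0)=U(0)=\Theta'(0)=0,\qquad F(0)=-p,\qquad\Theta(0)=\Theta_0:=\delta p/\alpha .
\end{equation}
By \eqref{kin}, we have $M'=R(\frac12-2\eps U/r)$. Therefore \eqref{dyn} may be integrated once, and is equivalent to
\begin{gather}
F=MU-p+2\eps\int_0^rRU^2\,\frac{ds}s,\label{mom}\\
(r\Theta)'=M\,r\Theta-J,\qquad J'=rS-\eps RU\Theta,\qquad J(0)=-\Theta_0 .\label{heat}
\end{gather}
Under \eqref{kin}, the function defined by the right-hand side of \eqref{mom} also satisfies
\begin{equation}\label{mom2}
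(rF)'=rMD-p+\eps E,\qquad E:=2\int_0^rRU^2\,\frac{ds}s-RU^2 .
\end{equation}

\subsection{Main results}

Our first statement provides the self-similar solution.

\begin{thm}\label{thm1}
Let $\mu>0$ and $\pi_0=0$, and assume {\rm(H1)} or {\rm(H2)}. There exists $\nu_0$, depending only on $\mu$ and, in case {\rm(H1)}, on $\pi_1$, such that the following holds if $\nu\ge\nu_0$. System \eqref{CNS} has a solution of the form \eqref{ansatz}, with a radial profile in $\cC^\infty(\R^3)$ and $\bar\theta>0$. For some constant $\rho^*>0$,
\begin{equation}\label{almost}
\Big|\frac{\bar\rho}{\rho^*}-1\Big|\le\frac{3\log\log\nu}{\log\nu}\quad\text{and}\quad\nabla\bar u\ge-\frac18\id\quad\text{on }\R^3 .
\end{equation}
For all $i\ge0$,
\begin{equation}\label{symbol}
\sup_{y\in\R^3}\ \langle y\rangle^{i+2}\big|\nabla^i(\bar\rho-\rho^*,\bar\theta)\big|+\langle y\rangle^{i+1}|\nabla^i\bar u|<\infty .
\end{equation}
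Finally, $y\cdot\bar u$ and $|y|^2\bar\theta$ have positive limits as $|y|\to\infty$.
\end{thm}

This solution has infinite energy, because of its decay at infinity. The same singularity arises from localized data.

\begin{thm}\label{thm2}
Let $\mu$, $\nu$, $\pi_1$, $\rho^*$ and $(\bar\rho,\bar u,\bar\theta)$ be as in Theorem \ref{thm1}. Let $\pi_0$ be any smooth function, and let $\theta^*\ge0$ and $\eta_0>0$. There exist $T>0$, $\omega>0$ and data with
\[
(\rho_0-\rho^*,u_0,\theta_0-\theta^*)\in\cC_c^\infty(\R^3),\qquad\theta_0\ge\theta^*,
\]
for which \eqref{CNS} has a smooth solution on $[0,T)\times\R^3$ such that $\theta\ge0$ and, with $y=x/\sqrt{T-t}$,
\begin{gather*}
|\rho(t,x)-\bar\rho(y)|\le\eta_0,\\
\big|\sqrt{T-t}\;u(t,x)-\bar u(y)\big|+\big|(T-t)(\theta(t,x)-\theta^*)-\bar\theta(y)\big|\le\eta_0\,(1-t/T)^\omega .
\end{gather*}
In particular, $\|u(t)\|_{L^\infty}$ and $\theta(t,0)$ blow up like $(T-t)^{-1/2}$ and $(T-t)^{-1}$. If $\nu$ is large and $\eta_0$ is small, then $\rho/\rho^*$ stays as close to $1$ as we please.
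\end{thm}

\begin{rem}
For $\pi_0=0$ and $\theta^*=0$, the data of Theorem \ref{thm2} satisfy the assumptions of \cite[Theorem 1.2]{CD}. So the local solutions found there need not be global, and upper and lower bounds on the density do not suffice to continue them. Moreover, by \eqref{symbol}, the solution of Theorem \ref{thm1} is bounded up to time $T$ in $\dot B^{3/p}_{p,1}\times\dot B^{3/p-1}_{p,\infty}\times\dot B^{3/p-2}_{p,\infty}$. This critical norm therefore does not prevent blow-up either.
\end{rem}

\begin{rem}
The singularity is not caused by a thermodynamic instability. Along the solution of Theorem \ref{thm1}, the quantities $\theta$, $P$, $\partial_\rho P$ and $\partial_\theta e$ are all positive.
\end{rem}

\begin{rem}
The ideal and van der Waals gases do not satisfy (H1) or (H2), and we do not know whether they admit such singularities. The threshold $\nu_0$ given by our proof is far beyond physical values. We make no claim on the stability of the blow-up.
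\end{rem}

\subsection{Schauder fixed point argument}\label{s:scheme}

The profile describes a thin expansion front, located at a radius $r_0$ of order $\sqrt L$. Inside the front, the gas is cold and almost at rest. Heat coming from outside raises its pressure and makes it expand against the bulk viscosity. Since $\pi_1$ is stiff, a slight expansion is enough to release that pressure. As the front shrinks, it creates less and less volume per unit time. The outer fluid is thus decelerated and put under tension, and the work of this tension supplies the heat. The outer flow is, up to its sign, that around Rayleigh's collapsing cavity \cite{rayleigh}, and the front resembles a flame with its preheating zone.

We use $\alpha$ as a parameter, in the interval $[\alpha_-,\alpha_+]:=[10^{-2},41e^7]$. In case (H1), we take $\eps=1/(b\rho_c)$, where $\rho_c$ is the large solution of $\pi_1(\rho_c)=\alpha\nu b\rho_c^2$. Then $b\rho_c=L+O(\ell)$ and $\varpi'/\varpi=-e^{-\eps Y}+O(\eps)$. In case (H2), we take $\eps=1/\gamma$ and $A\rho_c^{\gamma-1}=\alpha\nu\gamma$, so that $\varpi=e^{-Y}$. In both cases, $\rho_c$ and $\eps$ depend continuously on $\alpha$, and
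\begin{equation}\label{law}
\eps\le\frac2L,\qquad\frac{\varpi'}{\varpi}=-1+O\Big(\frac\ell L\Big),\qquad\varpi=(1+o(1))e^{-Y}\quad\text{for }-1\le Y\le2\ell .
\end{equation}
This is all that we shall use about $\pi_1$.

Let $C_0:=1+\sqrt{\alpha_+}$, $r_-:=\sqrt L/(6C_0)$ and $r_+:=3\sqrt L$. We denote by $\cK$ the convex set of all $(r_0,\alpha,\beta,D_\flat,F_\flat,\Theta_\flat)$ such that
\[
r_0\in[r_-,r_+],\qquad\alpha\in[\alpha_-,\alpha_+],\qquad\beta\in[1,3],
\]
and $D_\flat,F_\flat,\Theta_\flat$ are continuous functions of $\xi\in[2,\infty)$ with
\begin{equation}\label{box}
0\le D_\flat\le2\xi^{-2},\qquad|F_\flat|\le L\ell^{3/2}\xi^{-1/2},\qquad0\le\Theta_\flat\le L\ell^3\xi^{-2}.
\end{equation}
Given a point of $\cK$, we set
\[
p:=\beta r_0^2/4,\qquad\xi:=r/r_0 .
\]
On $[0,2r_0]$, we solve \eqref{kin}, \eqref{state}, \eqref{mom} and \eqref{heat} with the data \eqref{origin}, starting from the local solution of Lemma \ref{l:origin}. In doing so, we truncate the temperature in two places:
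\begin{equation}\label{trunc}
D=\alpha\widehat\Theta\varpi(Y)+\delta F,\qquad J'=rS-\eps RU\widehat\Theta,\qquad\widehat\Theta:=\min(\Theta^+,L\ell^3).
\end{equation}
For $r>2r_0$, we set $(D,F,\widehat\Theta):=(D_\flat,F_\flat,\Theta_\flat)(\xi)$. We continue $Y$, $U$ and $J$ by means of \eqref{kin} and of the equation for $J'$ in \eqref{trunc}. This defines $R$, $V$, $M$ and $E$ as well.

The equations for $r\Theta$ and $rF$ both have a mode with Gaussian growth. The solutions which are free of these modes are given by
\begin{equation}\label{sharp}
\begin{aligned}
r\Theta^\sharp(r)&:=\int_r^\infty e^{-\int_r^sM}J(s)\,ds&&(r>0),\\
rF^\sharp(r)&:=-\int_r^\infty e^{-\delta\int_r^sM}\big(sM\alpha\Theta^\sharp\varpi(Y)-p+\eps E\big)\,ds&&(r\ge2r_0),\\
D^\sharp&:=\alpha\Theta^\sharp\varpi(Y)+\delta F^\sharp&&(r\ge2r_0).
\end{aligned}
\end{equation}
We need the following three numbers to vanish:
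\[
\Phi_1:=\max_{[0,r_0]}Y-\frac12,\qquad\Phi_2:=\frac8{r_0^2}(\Theta-\Theta^\sharp)(r_0),\qquad\Phi_3:=\frac2{r_0^2}(F-F^\sharp)(2r_0).
\]
The first condition places the front at $r_0$, and the other two remove the growing modes. As in the usual proof of the Poincar\'e--Miranda theorem, we define $\cT:\cK\to\cK$ by forming
\begin{equation}\label{map}
\big(r_0-\Phi_1,\ \alpha+\Phi_2,\ \beta+\Phi_3,\ D^\sharp,\ F^\sharp,\ \Theta^\sharp\big),
\end{equation}
the last three entries being seen as functions of $\xi\ge2$, and replacing each entry, pointwise, by the nearest value allowed in $\cK$. We shall see that a fixed point of $\cT$ gives the desired profile.

\medbreak
Section \ref{s:apriori} contains the estimates for the truncated problem. Section \ref{s:main} proves the two theorems. Three lemmas on ordinary differential equations are gathered in the Appendix.

\section{A priori estimates for the profile equations}\label{s:apriori}

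Throughout this section, $\nu$ is large and we consider a point of $\cK$. We shall use the quantities
\[
z:=\frac{r^2-r_0^2}4,\qquad\vartheta:=\frac{8r\Theta}{r_0^3},\qquad w:=\frac{2rU}{r_0^2},\qquad j:=\frac{16J}{r_0^4},\qquad\kappa:=\frac{2M}r,
\]
and $\vartheta^\sharp:=8r\Theta^\sharp/r_0^3$. We regard them as functions of $r$, $\xi$ or $z$, as convenient. Note that $cL\le r_0^2\le9L$.

We begin with the interior of the front.

\begin{prop}\label{p:core}
The truncated problem has a solution on $[0,2r_0]$, and there
\begin{equation}\label{rough}
Y'\ge-\delta^{1/2},\qquad Y\le\ell+3\log\ell+C,\qquad|U|\le\ell r,\qquad|F|\le CL\ell .
\end{equation}
We have $\Phi_1<0$ if $r_0=r_-$, and $\Phi_1>0$ if $r_0=r_+$. If $\Phi_1=0$, then $Y(r_0)=\frac12$ and, for $0<r\le r_0$,
\begin{equation}\label{precursor}
0<\Theta(r)\le\Theta(r_0)e^{z/2}\le Cr_0^2e^{z/2},\qquad0\le Y(r)\le\delta^{1/3}+Ce^{z/2}.
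\end{equation}
\end{prop}

\begin{proof}
Let $q:=\Theta'/\Theta$. Near the origin, the equations give
\[
q=\frac r3+O(r^3),\qquad D=\frac{\delta p\,r^2}{6(1-\delta p\varpi'(0))}+O(r^4).
\]
Hence there is a largest $r_*\in(0,r_0]$ such that the solution exists on $(0,r_*)$ and satisfies there
\begin{equation}\label{boot}
D>0,\qquad q>r/4,\qquad0<\Theta<L\ell^3,\qquad Y<1/2 .
\end{equation}
On this interval $r^2V$ increases, so \eqref{kin} gives $0<U\le VY$. It follows that $R$ and $2V/r$ are $1+o(1)$, that $U/r\le\frac23Y$, and that $0\le F+p\le r^2/6$. As $p\ge r_0^2/4$, we get $-p\le F\le-p/3$. Thus $D\le\alpha\Theta$ and, since $\Theta$ increases, $U/r\le\alpha\Theta/3$. Consequently,
\begin{equation}\label{riccati}
q'+q^2+\frac2rq=R+Mq-\frac S\Theta\quad\text{with}\quad-(p+3\mu)\alpha\le\frac S\Theta\le3\mu\alpha Y .
\end{equation}
In particular $q'\le-q^2+r_0q+\alpha_+r_0^2$, whence $q\le C_0r_0$. All the unknowns are bounded, so the solution extends beyond $r_*$.

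Since $\alpha\Theta_0=\delta p$, we have $D\le\alpha(\Theta-\Theta_0)+\delta r^2$. Together with $\Theta\le\Theta_0e^{C_0r_0r}$, this gives $Y\le2\delta pe^{C_0r_0r}+\delta r^2$. As $C_0r_0r_-\le L/2$, we obtain
\begin{equation}\label{tiny}
Y\le\delta^{1/3}\quad\text{and}\quad\Theta\le\delta^{1/3}\qquad\text{for }r\le\min(r_*,r_-).
\end{equation}

Let us check that the first three conditions in \eqref{boot} still hold at $r_*$.
\begin{itemize}
\item If $D(r_*)=0$, then at this point $Y'=0$, $\alpha\Theta\varpi=-\delta F$ and $F'\ge-r_*$. So $D'=\delta(-Fq+F')\ge\delta r_*(p/12-1)>0$, which is impossible.
\item If $q(r_*)=r_*/4$, then \eqref{riccati} gives $q'\ge\frac25+\frac{r_*^2}{20}-3\mu\alpha Y$ at this point. This exceeds $\frac14$, by \eqref{tiny} if $r_*\le r_-$ and because $r_*$ is large otherwise. Again, this is impossible.
\item For $r_-\le r\le r_*$, we integrate $Y'=D/V$ over $[r-1/r_0,r]$, using $D\ge\frac12\alpha\Theta-\delta p$ and $q\le C_0r_0$. As $0\le Y\le\frac12$, we find $\Theta(r)\le Cr_0^2<L\ell^3$.
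\end{itemize}
Hence either $r_*=r_0$ or $Y(r_*)=\frac12$, and $r_*\ge r_-$ by \eqref{tiny}.

Beyond $r_*$, suppose that $-1\le Y\le2\ell$ and $|U|\le2\ell r$ up to some radius not exceeding $2r_0$. Then $R$ and $2V/r$ are $1+O(\ell/L)$, and $|F|\le CL\ell$. By \eqref{trunc} and \eqref{law}, we get $Y'\ge-\delta^{1/2}$ and $(e^Y)'\le C\sqrt L\,\ell^3$. Therefore $-o(1)\le Y\le\ell+3\log\ell+C$ and $\int_0^r|Y'|\le(1+o(1))\ell$. Since $r^2U=\int_0^rs^2VY'\,ds$, it follows that $|U|\le\ell r$. These bounds improve the assumed ones, $J'$ is bounded, and $r\Theta$ solves a linear equation. So the solution reaches $2r_0$ and satisfies \eqref{rough}.

If $r_*<r_0$, then $Y(r_*)=\frac12$ and $Y'(r_*)>0$, so that $\Phi_1>0$. This is the case if $r_0=r_+$, because $\Theta_0e^{r_*^2/8}\le\Theta(r_*)\le Cr_0^2$ implies $r_*^2\le8L+C$. If $r_0=r_-$, then $\Phi_1<0$ by \eqref{tiny}. Finally, if $\Phi_1=0$, then $r_*=r_0$ and $Y(r_0)=\frac12$. The bound on $\Theta$ in \eqref{precursor} follows from $q\ge r/4$. That on $Y$ follows from \eqref{tiny} and from $dY/dz\le C\Theta/r_0^2$ for $r_-\le r\le r_0$.
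\end{proof}

The next lemma expresses $w$ and $j$ in terms of $Y$, and describes the continuation to $r>2r_0$.

\begin{lem}\label{l:all}
On $(0,\infty)$, we have $-1\le Y\le2\ell$, $\kappa=1+O(\ell/L)$ and $|j|\le C\ell^2$. For $0<\xi\le2$,
\begin{align}
w&=\frac1\xi\int_0^\xi t^3\,dY(t)+o(1)\xi^2=\xi^2Y-\frac3\xi\int_0^\xi t^2Y\,dt+o(1)\xi^2,\label{w}\\
j&=w^2-2\beta w+2\int_0^\xi(w^2-\beta w)\,\frac{dt}t+o(1).\label{j}
\end{align}
The functions $Y$, $\kappa$, $j$ and $E$ have limits at infinity, and for $\xi\ge2$,
\begin{equation}\label{far}
\begin{gathered}
|U|\le C\ell r\xi^{-2},\qquad0\le Y_\infty-Y\le(2+o(1))\xi^{-2},\qquad|\kappa-\kappa_\infty|\le\frac{C\ell}L\xi^{-2},\\
|j-j_\infty|\le C\ell^{3/2}\xi^{-1/2},\qquad|E_\infty|+\xi^2|E-E_\infty|\le CL\ell^2 .
\end{gathered}
\end{equation}
Finally, for $\xi\ge1$,
\begin{equation}\label{mean}
\inf_{[\xi,\infty)}\frac j\kappa-\frac{C\ell^2}{L\xi^2}\ \le\ \xi\vartheta^\sharp(\xi)\ \le\ \sup_{[\xi,\infty)}\frac j\kappa+\frac{C\ell^2}{L\xi^2}\cdot
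\end{equation}
\end{lem}

\begin{proof}
Let first $r\le2r_0$. By \eqref{rough}, we have $\int_0^r|Y'|\le C\ell$ and $\int_0^rs|D|\,ds\le CL\ell$. Hence $r^2U=\frac12\int_0^rs^3Y'\,ds+O(\eps\ell^2r^3)$, which is \eqref{w}. With $W:=rU$, formula \eqref{mom} gives $F=\frac12W-p+O(\ell^2)$. The terms of $J'$ containing $\mu$ contribute $O(L\ell^2)$ to $J$, and the term containing $\widehat\Theta$ contributes $O(L\ell^4)$. Since $rD=W'+W/r$, we get
\[
J=\int_0^r\Big(\frac W2-p\Big)\Big(W'+\frac Ws\Big)ds+O(L\ell^4),
\]
which is \eqref{j}.

For $\xi\ge2$, the bounds on $U$ and $Y$ follow by integrating \eqref{kin} with $0\le D\le2\xi^{-2}$. They imply those on $\kappa$ and $E$. By \eqref{box}, we also have $|J'|\le CrL\ell^{3/2}\xi^{-5/2}$, that is, $|dj/d\xi|\le C\ell^{3/2}\xi^{-3/2}$. This proves \eqref{far}, and the first assertion follows.

Lastly, the definition of $\Theta^\sharp$ reads
\begin{equation}\label{thsharp}
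\vartheta^\sharp(z)=\int_z^\infty e^{-\int_z^{z'}\kappa}\ \frac j\xi(z')\,dz' .
\end{equation}
So $\vartheta^\sharp(z)$ is the mean of $j/(\kappa\xi)$ for the probability measure $\kappa\,e^{-\int_z^{z'}\kappa}dz'$ on $[z,\infty)$. As $0\le1-\xi(z)/\xi(z')\le2(z'-z)/r^2$, this gives \eqref{mean}.
\end{proof}

We now come to the front, and to the region just behind it.

\begin{prop}\label{p:front}
Assume that $\Phi_1=0$. Then $\Phi_2>0$ if $\alpha=\alpha_-$, and $\Phi_2<0$ if $\alpha=\alpha_+$. If in addition $\Phi_2=0$, then $0<\Theta=\Theta^\sharp\le CL\ell^2$ on $(0,2r_0]$, and at $r=2r_0$ we have
\begin{equation}\label{exit}
j=(1+o(1))\ell^2,\qquad e^{Y}=(1+o(1))\frac3{32}\alpha r_0^2\ell^2 .
\end{equation}
\end{prop}

\begin{proof}
Consider any sequence of values $\nu\to\infty$ and of points of $\cK$ with $\Phi_1=0$. It is enough to prove the assertions along a subsequence. We may thus assume that $\alpha$ and $\beta$ converge, and we keep the same letters for their limits. Let $z_1:=3r_0^2/4$ be the value of $z$ at $r=2r_0$. For $\frac12\le\xi\le2$,
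\begin{equation}\label{zeq}
\frac{d\vartheta}{dz}=\kappa\vartheta-\frac j\xi,\qquad\frac{d\,e^Y}{dz}=(1+o(1))\frac{\alpha}{2\xi^3}\,\widehat\vartheta+O(\delta^{1/2}),
\end{equation}
where $\widehat\vartheta:=8r\widehat\Theta/r_0^3$. Note that $\widehat\vartheta\le\vartheta^+$, with equality if $\vartheta\le c\ell^3$.

\smallbreak\noindent{\sl First step: the planar limit.}
By \eqref{w}, \eqref{j} and $Y'\ge-\delta^{1/2}$, we have $-C\le j\le C(1+Y^2)$ for $0\le z\le z_1$. Since $\vartheta\le C$ at $z=0$, equations \eqref{zeq} give in turn
\begin{equation}\label{growth}
\vartheta\le Ce^{2z},\qquad Y\le C(1+z),\qquad|j|\le C(1+z)^2 .
\end{equation}
The last bound also holds for $z\ge z_1$, by Lemma \ref{l:all}. In view of \eqref{precursor} and \eqref{zeq}, a subsequence of $(Y,\vartheta)$ converges, locally uniformly in $z\in\R$, to some $(\bar Y,\bar\vartheta)$.

For bounded $z$ we have $\xi\to1$, while $Y\to0$ at each fixed $\xi<1$ by \eqref{precursor}. Hence $\int_0^\xi t^2Y\,dt$ and the integral in \eqref{j} tend to $0$, and $j\to\bar Y(\bar Y-2\beta)$. So $(\bar Y,\bar\vartheta)$ fulfills the assumptions of Lemma \ref{l:planar}. By \eqref{thsharp}, \eqref{growth} and dominated convergence,
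\[
\Phi_2=(\vartheta-\vartheta^\sharp)|_{z=0}\ \longrightarrow\ \Psi:=\bar\vartheta(0)-\int_0^\infty e^{-z}\,\bar Y(\bar Y-2\beta)\,dz .
\]
The signs of $\Phi_2$ for $\alpha=\alpha_\pm$ now follow from Lemma \ref{l:planar}.

\smallbreak\noindent{\sl Second step: behind the front.}
Assume that $\Phi_2=0$. Then $\vartheta=\vartheta^\sharp$ for $r\le2r_0$, since both solve the same linear equation. As $\Psi=0$, Lemma \ref{l:planar} shows that $\bar\vartheta>0$ on $[0,\infty)$, and that $\bar Y(z_*)=20$ for some $z_*>0$. So $\vartheta>0$ on $[0,z_*]$.

On $[z_*,z_1]$, the first formula in \eqref{w} gives $w\ge9$. The part of the integral in \eqref{j} corresponding to $z\le z_*$ is $o(1)$, and the rest is nonnegative. Hence $j\ge26$ on $[z_*,z_1]$. By \eqref{thsharp}, it follows that
\[
\vartheta\ge6-C\ell^2e^{-\ell/2}\ge1\quad\text{on }[z_*,z_1-\ell].
\]
On this interval we thus have $de^Y/dz\ge c$. As $z\ge cL(\xi-1)$, we deduce from this and from \eqref{rough} that $Y/\ell\to1$ locally uniformly for $\xi\in(1,2]$. On the other hand, $Y/\ell$ is bounded, and tends to $0$ on $[0,1]$. Passing to the limit in \eqref{w} and \eqref{j}, we find
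\[
\frac w\ell\to\frac1\xi\quad\text{and}\quad\frac j{\ell^2}\to\frac1{\xi^2}+2\int_1^\xi\frac{dt}{t^3}=1,
\]
locally uniformly on $(1,2]$. By \eqref{far}, $j/\ell^2\to1$ uniformly on $[2,\infty)$ as well. Then \eqref{mean} shows that $|\vartheta|\le C\ell^2$ on $[1,2]$, and that $\xi\vartheta/\ell^2\to1$ locally uniformly on $(1,2]$. Thus $0<\Theta\le CL\ell^2$ on $(0,2r_0]$, and $\widehat\vartheta=\vartheta$. Finally, since $dz=\frac12r_0^2\xi\,d\xi$, integrating \eqref{zeq} yields
\[
e^{Y(2r_0)}=(1+o(1))\frac{\alpha r_0^2\ell^2}4\int_1^2\frac{d\xi}{\xi^3}=(1+o(1))\frac3{32}\alpha r_0^2\ell^2 .\qedhere
\]
\end{proof}

It remains to study the far field, which selects $\beta$.

\begin{prop}\label{p:far}
Assume that $\Phi_1=\Phi_2=0$. Then $\Phi_3>0$ if $\beta=1$, and $\Phi_3<0$ if $\beta=3$. If in addition $\Phi_3=0$, then for $\xi\ge2$,
\begin{equation}\label{inside}
\tfrac12\le\xi^2D^\sharp\le\tfrac32,\qquad|F^\sharp|\le CL\ell\,\xi^{-1/2},\qquad cL\ell^2\le\xi^2\Theta^\sharp\le CL\ell^2 .
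\end{equation}
\end{prop}

\begin{proof}
Let $\xi\ge2$. By \eqref{far}, \eqref{mean} and \eqref{exit},
\begin{equation}\label{thfar}
\xi\vartheta^\sharp=\frac{j_\infty}{\kappa_\infty}+O(\ell^{3/2}\xi^{-1/2}),\qquad\frac{j_\infty}{\kappa_\infty}=(1+o(1))\ell^2 .
\end{equation}
This gives the bounds on $\Theta^\sharp$. Next, let
\[
B:=\xi^2\alpha\Theta^\sharp\varpi(Y)=\frac{\alpha r_0^2}8\,\xi\vartheta^\sharp\,\varpi(Y).
\]
From \eqref{law}, \eqref{exit} and \eqref{thfar}, we get $B=(\frac43+o(1))e^{Y(2r_0)-Y}$. Hence, by \eqref{far},
\begin{equation}\label{B}
\tfrac43e^{-1/2}-o(1)\le B\le\tfrac43+o(1),\qquad B=B_\infty+O(\xi^{-1/2}).
\end{equation}
Set $\sigma:=\delta r_0^2$ and $g:=\xi F^\sharp/r_0^2$. By \eqref{sharp}, $g$ is the bounded solution of
\begin{equation}\label{g}
\frac{dg}{d\xi}=\frac{\sigma\kappa\xi}2\,g+h,\qquad h:=\frac{\kappa B}2-\frac\beta4+\frac{\eps E}{r_0^2}\cdot
\end{equation}
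According to \eqref{far} and \eqref{B},
\[
h=h_\infty+O(\xi^{-1/2}),\qquad h_\infty=\frac{B_\infty}2-\frac\beta4+o(1).
\]
As $|F(2r_0)|\le CL\ell$ and $\ell\le\sigma^{-1/4}$, we deduce that
\[
\Phi_3=h_\infty I+O(\sigma^{-1/4}),\qquad I:=\int_2^\infty e^{-\frac\sigma2\int_2^\xi t\kappa\,dt}\,d\xi\ge c\,\sigma^{-1/2}.
\]
By \eqref{B}, we have $h_\infty\ge\frac18$ if $\beta=1$, and $h_\infty\le-\frac1{13}$ if $\beta=3$. Since $\sigma\to0$, this gives the signs of $\Phi_3$.

If $\Phi_3=0$, then $h_\infty=O(\sigma^{1/4})$ and $g(2)=O(\ell)$. We solve \eqref{g} starting from $\xi=2$ when $\xi\le\sigma^{-1/2}$, and starting from infinity otherwise. This gives
\[
|g|\le C(\ell+\xi^{1/2})\quad\text{for }\xi\le\sigma^{-1/2},\qquad|g|\le C\sigma^{-3/4}\xi^{-1}\quad\text{for }\xi\ge\sigma^{-1/2}.
\]
In both ranges, $|g|\le C\ell\xi^{1/2}$ and $\sigma\xi|g|\le C\ell\sigma^{1/4}=o(1)$. Since $\xi^2D^\sharp=B+\sigma\xi g$, the proof of \eqref{inside} is complete.
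\end{proof}

\section{Proof of the main theorems}\label{s:main}

\subsection{The fixed point scheme}\label{s:fixed}

We fix $\nu$ so large that the results of Section \ref{s:apriori} apply, and prove Theorem \ref{thm1}.

\medbreak\noindent{\sl First step: existence of a fixed point.}
The set $\cK$ is closed and convex in the Fr\'echet space $\R^3\times\cC([2,\infty))^3$, endowed with locally uniform convergence. By Lemma \ref{l:origin} and Proposition \ref{p:core}, the solution on $[0,2r_0]$ depends continuously on $(r_0,\alpha,\beta)$, since the truncated equations are locally Lipschitz for $r>0$. Lemma \ref{l:all} provides Gaussian majorants for the integrands in \eqref{sharp}, so $\cT$ is continuous. The functions $\Theta^\sharp$, $F^\sharp$ and $D^\sharp$ are locally Lipschitz, uniformly over $\cK$, so $\cT(\cK)$ is relatively compact. By the Schauder--Tychonoff theorem, $\cT$ has a fixed point.

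\medbreak\noindent{\sl Second step: removal of the truncations.}
At a fixed point, \eqref{map} shows that $\Phi_1>0$ is possible only if $r_0=r_-$, and $\Phi_1<0$ only if $r_0=r_+$. Proposition \ref{p:core} excludes both cases, so $\Phi_1=0$. Likewise, $\Phi_2>0$ forces $\alpha=\alpha_+$ and $\Phi_2<0$ forces $\alpha=\alpha_-$. Hence $\Phi_2=0$ by Proposition \ref{p:front}. In the same way, $\Phi_3=0$ by Proposition \ref{p:far}.

It follows that $\widehat\Theta=\Theta=\Theta^\sharp>0$ on $(0,2r_0]$. By \eqref{inside}, the functions $(D^\sharp,F^\sharp,\Theta^\sharp)$ satisfy \eqref{box}, so they coincide with $(D_\flat,F_\flat,\Theta_\flat)$. We set $\Theta:=\Theta^\sharp$ for $r>2r_0$. Then $\Theta$, $F$ and $D$ are continuous at $2r_0$, and \eqref{kin}, \eqref{state}, \eqref{heat} and \eqref{mom2} hold on $(0,\infty)$. Both sides of \eqref{mom} satisfy \eqref{mom2} and they agree at $2r_0$, so \eqref{mom} holds too. We have thus solved \eqref{kin}--\eqref{dyn}. The solution is smooth for $r>0$ because $V>0$, and the profile is smooth at the origin by Lemma \ref{l:origin}.

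Let $\rho^*:=\rho_ce^{-\eps Y_\infty}$. By \eqref{rough} and \eqref{far}, we have $|Y-Y_\infty|\le(1+o(1))\ell$. The eigenvalues of the symmetric matrix $\nabla\bar u$ are $\eps U/r$ and $\eps(D-2U/r)$, and both are at least $-C\ell/L$. This proves \eqref{almost}.

\medbreak\noindent{\sl Last step: behavior at infinity.}
By \eqref{thfar}, $r^2\Theta$ has a positive limit. Since $F\to0$ and $U=O(1/r)$, formula \eqref{mom} shows that $rU$ has a limit. This limit is positive because $r^2D\ge r_0^2/2$ for $r\ge2r_0$.

To prove \eqref{symbol}, we use the classes $\cS^d_i$ of Lemma \ref{l:symbol}. We know that $D$, $\Theta$ and $F=\nu(D-\alpha\Theta\varpi)$ are in $\cS^{-2}_0$. Assume that they are in $\cS^{-2}_i$. Then \eqref{kin} and \eqref{heat} give
\[
U\in\cS^{-1}_{i+1},\qquad Y-Y_\infty\in\cS^{-2}_{i+1},\qquad M\in\cS^1_{i+1},\qquad J,\,E\in\cS^0_{i+1}.
\]
Lemma \ref{l:symbol}, applied to the first equation of \eqref{heat}, yields $\Theta\in\cS^{-2}_{i+1}$. Applied to
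\[
(rF)'=\delta M\,rF+rM\alpha\Theta\varpi(Y)-p+\eps E,
\]
it then yields $F\in\cS^{-2}_{i+1}$, whence $D\in\cS^{-2}_{i+1}$. So \eqref{symbol} follows by induction, and Theorem \ref{thm1} is proved.\qed

\subsection{Proof of Theorem \ref{thm2}}

We show that the profile has only finitely many unstable directions, and we use them to correct the error made by cutting it off. The combination of a linear dichotomy, a high order energy estimate and Brouwer's theorem is borrowed from \cite{MRRS} (see also \cite{BCG,CGSS}). Of the profile, we use only \eqref{almost}, \eqref{symbol} and $\bar\theta>0$, and the notation of Section \ref{s:apriori} is no longer in force.

We rely on the classical local theory (see e.g. \cite{danchin1,MN}). Data with $(\rho_0-\rho^*,u_0,\theta_0-\theta^*)\in H^\infty$ and $\inf\rho_0>0$ generate a unique local solution in the same class. It depends continuously on the data, and persists as long as $(\rho,\rho^{-1},u,\theta)$ is bounded in $W^{3,\infty}$.

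Let $0<T\le1$, $s:=\log(T/(T-t))$ and $y:=x/\sqrt{T-t}$. We write
\[
\rho=\tilde\rho,\qquad u=\frac{\tilde u}{\sqrt{T-t}},\qquad\theta=\theta^*+\frac{\tilde\theta}{T-t},\qquad(\tilde\rho,\tilde u,\tilde\theta)=(\bar\rho,\bar u,\bar\theta)+Z(s,y).
\]
With
\begin{align*}
\mathcal F(\rho,u,\theta)&:=\rho^{-1}\big(\cL u-\nabla(\theta\pi_1(\rho))\big)-u\cdot\nabla u,\\
\mathcal G(\rho,u,\theta)&:=\rho^{-1}\big(\Delta\theta+\tau:\nabla u-\theta\pi_1(\rho)\dive u\big)-u\cdot\nabla\theta,
\end{align*}
the perturbation $Z=(a,v,\phi)$ satisfies
\begin{equation}\label{pert}
\left\{\begin{aligned}
&\partial_sa+(\tfrac y2+\tilde u)\cdot\nabla a=-\tilde\rho\dive v-v\cdot\nabla\bar\rho-a\dive\bar u,\\
&\partial_sv+\tfrac12v+\tfrac y2\cdot\nabla v=\mathcal F(\tilde\rho,\tilde u,\tilde\theta)-\mathcal F(\bar\rho,\bar u,\bar\theta)-\frac{Te^{-s}}{\tilde\rho}\nabla\big((\pi_0+\theta^*\pi_1)(\tilde\rho)\big),\\
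&\partial_s\phi+\phi+\tfrac y2\cdot\nabla\phi=\mathcal G(\tilde\rho,\tilde u,\tilde\theta)-\mathcal G(\bar\rho,\bar u,\bar\theta)-\frac{Te^{-s}}{\tilde\rho}\,\theta^*\pi_1(\tilde\rho)\dive\tilde u .
\end{aligned}\right.
\end{equation}
We write this as $\partial_sZ=\mathbf AZ+\mathbf N$, where $\mathbf A$ is the linearization at $Z=0$ of the system with $T=0$.

For $i\ge2$, let $X^i$ be the Hilbert space of triplets $Z$ such that $\nabla a,v\in L^6$ and
\[
\|Z\|_{X^i}^2:=\|a\|_{L^2(B(0,1))}^2+\|\nabla^2a\|_{H^{i-2}}^2+\|\nabla v\|_{H^{i-1}}^2+\|\phi\|_{H^i}^2<\infty .
\]
By Hardy's inequalities, $\cC_c^\infty$ is dense in $X^i$. By Sobolev's and Morrey's inequalities,
\begin{equation}\label{sob}
\big\|\big(\langle y\rangle^{-1/2}a,\nabla a,v,\phi\big)\big\|_{L^\infty}\le C\|Z\|_{X^3}.
\end{equation}
Among the derivatives of $Z$ of order at most $i$, only $a$, $\nabla a$ and $v$ are not controlled in $L^2$ by $\|Z\|_{X^i}$. When the derivatives entering the norm of $X^i$ are applied to \eqref{pert}, each term in which no other derivative of $Z$ appears has a coefficient $O(\langle y\rangle^{-3})$, thanks to \eqref{symbol}. By \eqref{sob}, such terms are in $L^2$. The only exceptions are in the terms containing $T$. There, we also use $\dive\bar u\in L^2$ and $\|\nabla a\|_{L^4}^2\le C\|a\|_{L^\infty}\|\nabla^2a\|_{L^2}$. The usual product and composition estimates are therefore available. In particular, if $i\ge5$ and $\|a\|_{L^\infty}+\|Z\|_{X^{i+2}}$ is small, then
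\begin{equation}\label{N}
\|\mathbf N\|_{X^i}\le C\big(\|a\|_{L^\infty}+\|Z\|_{X^{i+2}}\big)\|Z\|_{X^{i+2}}+CTe^{-s}.
\end{equation}

\medbreak\noindent{\sl First step: high order estimates.}
We claim that there is $m_0\ge5$ with the following property. If $i\ge m_0$ and $\|a\|_{L^\infty}+\|Z\|_{X^i}$ is small enough, then
\begin{equation}\label{high}
\frac d{ds}\|\nabla^iZ\|_{L^2}^2+\|\nabla^iZ\|_{L^2}^2\le C_i\big(\|Z\|_{X^2}^2+T^2e^{-2s}\big).
\end{equation}
Let $Q:=\|Z\|_{X^{i-1}}+\|\nabla^i(v,\phi)\|_{L^2}+Te^{-s}$. Below, $C_*$ and $c_*$ are positive constants that do not depend on $i$.

By \eqref{almost}, the symmetric part of $\nabla(\frac y2+\tilde u)$ is at least $\frac14\id$. Apply $\nabla^i$ to the first equation of \eqref{pert} and multiply by $\nabla^ia$. The $i$ terms in which exactly one derivative falls on the transport field add up to at least $\frac i4|\nabla^ia|^2$. Hence
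\[
\frac12\frac d{ds}\|\nabla^ia\|_{L^2}^2+\Big(\frac i4-C_*\Big)\|\nabla^ia\|_{L^2}^2\le\big(C_*\|\nabla^{i+1}v\|_{L^2}+C_iQ\big)\|\nabla^ia\|_{L^2}.
\]
Next, apply $\nabla^{i-1}$ to the other two equations. Their right-hand sides become $\tilde\rho^{-1}\cL\nabla^{i-1}v$ and $\tilde\rho^{-1}\Delta\nabla^{i-1}\phi$, up to terms bounded in $L^2$ by $C_*\|\nabla^ia\|_{L^2}+C_iQ$. We multiply by $-\Delta\nabla^{i-1}(v,\phi)$. The dilation terms give nonnegative contributions, and integrations by parts show that
\[
\int\tilde\rho^{-1}\cL f\cdot\Delta f\,dy\ge c_*\|\nabla^2f\|_{L^2}^2-C\|\nabla f\|_{L^2}^2,
\]
and similarly with $\Delta$ in place of $\cL$. Therefore
\begin{multline*}
\frac12\frac d{ds}\|\nabla^i(v,\phi)\|_{L^2}^2+c_*\|\nabla^{i+1}(v,\phi)\|_{L^2}^2\\
\le\big(C_*\|\nabla^ia\|_{L^2}+C_iQ\big)\|\nabla^{i+1}(v,\phi)\|_{L^2}+C_iQ^2 .
\end{multline*}
For large $i$, adding the two inequalities and using Young's inequality gives
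\[
\frac12\frac d{ds}\|\nabla^iZ\|_{L^2}^2+\|\nabla^iZ\|_{L^2}^2+\frac{c_*}2\|\nabla^{i+1}(v,\phi)\|_{L^2}^2\le C_iQ^2 .
\]
By interpolation, $Q$ is bounded by an arbitrarily small multiple of $\|\nabla^ia\|_{L^2}+\|\nabla^{i+1}(v,\phi)\|_{L^2}$, plus $C(\|Z\|_{X^2}+Te^{-s})$. This proves \eqref{high}. The same computation gives \eqref{high} for the solutions of $\partial_sZ=\mathbf AZ$, with $T=0$ and with no smallness condition.

\medbreak\noindent{\sl Second step: the linearized system.}
We fix $m:=m_0+2$ and write $\mathbf A=\mathbf A_\infty+\mathbf K$, where
\[
\mathbf A_\infty Z:=-\frac y2\cdot\nabla Z+\Big(-\rho^*\dive v,\ -\frac v2+\frac{\cL v-\pi_1(\rho^*)\nabla\phi}{\rho^*},\ -\phi+\frac{\Delta\phi}{\rho^*}\Big).
\]
The operator $\mathbf K$ has order two, and its coefficients and all their derivatives tend to $0$ at infinity. By the observation following \eqref{sob} and Rellich's theorem, $\mathbf K$ is compact from $X^5$ to $X^2$.

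In the energy estimates for $\mathbf A_\infty$, the dilation terms damp each of $\|\nabla^2a\|_{L^2}$, $\|\nabla v\|_{H^1}$ and $\|\phi\|_{H^2}$ at a rate at least $\frac14$. The coupling is triangular. The term coming from $\dive v$ is absorbed by the dissipation $\|\nabla^2v\|_{H^1}^2$, and that coming from $\nabla\phi$ is bounded by $C\|\nabla^2v\|_{H^1}\|\phi\|_{H^2}$. So, for a large constant $K$, the quantity
\[
\mathcal E:=\|\nabla^2a\|_{L^2}^2+K\|\nabla v\|_{H^1}^2+K^2\|\phi\|_{H^2}^2
\]
satisfies, along the solutions of $\partial_sZ=\mathbf AZ$,
\begin{equation}\label{low}
\frac{d\mathcal E}{ds}+\frac14\mathcal E\le C\|\mathbf KZ\|_{X^2}^2 .
\end{equation}
We also have $\|\partial_sa\|_{L^2(B(0,1))}\le C\|Z\|_{X^3}$.

In the variables $(t,x)$, the equation $\partial_sZ=\mathbf AZ$ is a linear transport equation coupled with a linear parabolic system, with smooth bounded coefficients on compact subintervals of $[0,T)$. It is thus solvable in $H^\infty$. By density and the above estimates, it defines a strongly continuous semigroup $e^{s\mathbf A}$ on $X^m$. The estimates in $X^{m_0}$ give uniqueness in $\cC([0,s];X^m)$, so Duhamel's formula is valid in this class.

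Let $Z_n$ tend weakly to $0$ in $X^m$, with $\|Z_n\|_{X^m}\le1$. For each $s$, the sequence $\mathbf Ke^{s\mathbf A}Z_n$ tends to $0$ in $X^2$, and the first component of $e^{s\mathbf A}Z_n$ tends to $0$ in $L^2(B(0,1))$. Integrating \eqref{low} and then \eqref{high}, we obtain by dominated convergence
\[
\limsup_{n\to\infty}\|e^{s\mathbf A}Z_n\|_{X^m}\le Ce^{-s/8}.
\]
As $X^m$ is a Hilbert space, this means that the essential norm of $e^{s\mathbf A}$ is at most $Ce^{-s/8}$. By \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}, the spectrum of $\mathbf A$ in $\{\operatorname{Re}\ge-\frac1{16}\}$ then consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover, if $\Pi$ is the spectral projection associated with those having nonnegative real part, there is $\omega\in(0,\frac18)$ such that
\begin{equation}\label{stable}
\|e^{s\mathbf A}(\id-\Pi)\|_{X^m\to X^m}\le Ce^{-2\omega s}.
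\end{equation}
On the finite dimensional space $X_u:=\Pi X^m$, we choose a scalar product, with norm $|\cdot|$, such that
\begin{equation}\label{unstable}
(\mathbf A\zeta,\zeta)\ge-\tfrac\omega2|\zeta|^2\quad\text{for all }\zeta\in X_u .
\end{equation}
By density, there is a linear map $\mathbf J:X_u\to\cC_c^\infty$ with $\Pi\mathbf J=\id$.

\medbreak\noindent{\sl Last step: choice of the data.}
Let $\eta>0$ be small and $T:=\eta^2$. Let $\chi\in\cC_c^\infty$, with $0\le\chi\le1$, be a cut-off function equal to $1$ on the supports of all elements of $\mathbf JX_u$. By \eqref{symbol}, after dilating $\chi$ we may assume that
\[
Z_\chi:=(\chi-1)(\bar\rho-\rho^*,\bar u,\bar\theta)\quad\text{satisfies}\quad\|Z_\chi\|_{X^{m+2}}+\|Z_\chi\|_{L^\infty}\le\eta .
\]
For $\zeta\in X_u$ with $|\zeta|\le\eta$, we solve \eqref{pert} with
\[
Z(0)=Z_\chi+\mathbf J(\zeta-\Pi Z_\chi).
\]
Then $\Pi Z(0)=\zeta$, and $(\rho_0-\rho^*,u_0,\theta_0-\theta^*)\in\cC_c^\infty$. As $\bar\theta>0$, we have $\theta_0\ge\theta^*$ if $\eta$ is small. The maximum principle for \eqref{temp} then gives $\theta\ge0$.

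Suppose that, on some interval $[0,s_1]$,
\begin{equation}\label{trap}
|\Pi Z(s)|\le\eta e^{-\omega s}
\end{equation}
and $\|a(s)\|_{L^\infty}+e^{\omega s}\|Z(s)\|_{X^{m+2}}\le\eta^{3/4}$. By \eqref{N}, we have $\|\mathbf N\|_{X^m}\le C\eta^{3/2}e^{-\omega s}$. Duhamel's formula, \eqref{stable} and \eqref{trap} give $\|Z(s)\|_{X^m}\le C\eta e^{-\omega s}$. Inequality \eqref{high} with $i=m+2$ upgrades this to the same bound in $X^{m+2}$. By \eqref{sob}, the right-hand side of the first equation of \eqref{pert} is then bounded in $L^\infty$ by $C\eta e^{-\omega s}$, and we may integrate along characteristics. Altogether,
\begin{equation}\label{final}
\|a(s)\|_{L^\infty}+e^{\omega s}\|Z(s)\|_{X^{m+2}}\le C\eta,
\end{equation}
with $C$ independent of $\eta$ and $s_1$. For small $\eta$, a continuity argument therefore shows that the solution exists and satisfies \eqref{final} as long as \eqref{trap} holds.

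At the first time of equality in \eqref{trap}, inequality \eqref{unstable} gives
\[
\frac12\frac d{ds}\big(e^{2\omega s}|\Pi Z|^2\big)\ge\frac\omega2\eta^2-C\eta^{5/2}>0 .
\]
Assume that such a time $s(\zeta)$ exists for every $\zeta$. By this transversality, it depends continuously on $\zeta$. Moreover, it vanishes if $|\zeta|=\eta$. Then $\zeta\mapsto e^{\omega s(\zeta)}\Pi Z(s(\zeta))$ is a continuous retraction of the closed ball of radius $\eta$ in $X_u$ onto its boundary, which is impossible. So for some $\zeta$, the bounds \eqref{trap} and \eqref{final} hold for all $s\ge0$. In view of \eqref{sob}, Theorem \ref{thm2} follows by taking $\eta$ small enough.\qed

\section{Appendix}

We prove here the three lemmas on ordinary differential equations that were used above.

\subsection{The profile near the origin}

\begin{lem}\label{l:origin}
For $p>0$, Problem \eqref{kin}--\eqref{origin} has a unique solution near $r=0$ such that $Y$, $U/r$, $F$ and $\Theta$ are smooth functions of $r^2$. It depends continuously on $(\alpha,p)$.
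\end{lem}

\begin{proof}
Let $\Omega:=U/r$, $\Gamma:=\Theta'/r$ and $X:=(F,\Theta,Y,\Omega,\Gamma)$. The quantities $D$, $R$ and $S$ are smooth functions of $X$, and the equations read
\begin{gather*}
rF'=r^2R\big(\tfrac12\Omega+(\tfrac12+\eps\Omega)(D-2\Omega)\big),\qquad r\Theta'=r^2\Gamma,\qquad rY'=\frac D{\frac12+\eps\Omega},\\
r\Omega'=D-3\Omega,\qquad r\Gamma'=-3\Gamma+R\Theta+r^2R(\tfrac12+\eps\Omega)\Gamma-S .
\end{gather*}
The right-hand side vanishes at $r=0$, $X=X_0:=(-p,\Theta_0,0,0,\Theta_0/3)$. Its Jacobian matrix $\mathsf B$ with respect to $X$ at this point is triangular, with diagonal entries $0$, $0$, $2\delta p\varpi'(0)$, $-3$, $-3$. All of them are nonpositive. Writing $X=X_0+\varsigma\,\Xi(\varsigma)$ with $\varsigma=r^2$, we get
\[
2\varsigma\,\Xi'+(2-\mathsf B)\Xi=f_0+\varsigma f_1(\varsigma,\Xi),
\]
where $f_0$ is constant and $f_1$ is smooth. The bounded solutions of this equation are the fixed points of
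\[
\Xi\longmapsto\frac12\int_0^1t^{-\mathsf B/2}\big(f_0+t\varsigma f_1(t\varsigma,\Xi(t\varsigma))\big)\,dt .
\]
The kernel grows at most like a power of $|\log t|$. So, for each $i\ge0$, this map is a contraction of a ball of $\cC^i([0,\varsigma_i])$, for the norm $\sum_{n\le i}\varsigma_i^n\|\Xi^{(n)}\|_{L^\infty}$, provided $\varsigma_i$ is small. This holds locally uniformly in the parameters, and the lemma follows.
\end{proof}

\subsection{The planar front}

\begin{lem}\label{l:planar}
Let $\alpha>0$ and $\beta\in[1,3]$. Let $(Y,\vartheta)$ be a solution on $\R$ of
\[
\vartheta'=\vartheta-G,\qquad(e^Y)'=\frac\alpha2\vartheta^+,\qquad G:=Y(Y-2\beta),
\]
such that $Y(-\infty)=0$, $Y(0)=\frac12$, and $0\le\vartheta(z)\le\vartheta(0)e^{z/2}$ for $z\le0$. Then $\Psi:=\vartheta(0)-\int_0^\infty e^{-z}G\,dz$ is finite, and:
\begin{enumerate}
\item if $\Psi\ge0$, then $\vartheta>0$ on $[0,\infty)$ and $Y(+\infty)=+\infty$;
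\item if $\alpha=41e^7$, then $\Psi<0$;
\item if $\alpha=10^{-2}$, then $\Psi>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\vartheta_0:=\vartheta(0)$. The function $Y$ is nonnegative and nondecreasing, and $\frac12\le\frac\alpha2\int_{-\infty}^0\vartheta\le\alpha\vartheta_0$. Since $G\ge-9$, we have for $z\ge0$
\begin{equation}\label{planar}
\vartheta\le(\vartheta_0+9)e^z,\qquad e^Y\le2+\frac\alpha2(\vartheta_0+9)e^z .
\end{equation}
So $\Psi$ is finite, and
\[
\vartheta(z)=e^z\Psi+\int_z^\infty e^{z-z'}G(z')\,dz' .
\]

(1) As long as $Y\le2\beta$, we have $\vartheta'\ge\vartheta$. Hence $Y$ crosses the value $2\beta$ at some $z_2>0$, and $\vartheta>0$ on $[0,z_2]$. For $z>z_2$, the function $G$ is positive and nondecreasing. If $\Psi\ge0$, it follows that $\vartheta\ge G>0$ there, and therefore $Y\to\infty$.

(2) Assume that $\Psi\ge0$. Then $\vartheta\ge0$ on $\R$, and $(\vartheta^2)'=\frac4\alpha(e^Y)'(\vartheta-G)$. Integrating from $-\infty$, we find $\vartheta^2\le40e^7/\alpha<1$ as long as $\vartheta\le1$ and $Y\le7$. So $\vartheta<1$ when $Y$ reaches $7$. This contradicts $\vartheta\ge G\ge7$ at that point.

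(3) Here $\vartheta_0\ge50$, and \eqref{planar} gives $Y\le z+\log(\vartheta_0+9)$. As $G\le Y^2$, we get
\[
\Psi\ge\vartheta_0-2-2\log(\vartheta_0+9)-\log^2(\vartheta_0+9)>0 .\qedhere
\]
\end{proof}

\subsection{Decay of derivatives}

We denote by $\cS^d_i$ the set of $f\in\cC^i([1,\infty))$ such that $f^{(n)}=O(r^{d-n})$ for $0\le n\le i$.

\begin{lem}\label{l:symbol}
Let $M\in\cS^1_i$ satisfy $M\ge cr$ for some $c>0$, and let $g\in\cS^d_i$. If $f$ has at most polynomial growth and $f'=Mf-g$, then $f\in\cS^{d-1}_i$.
\end{lem}

\begin{proof}
We have $f(r)=\int_r^\infty e^{-\int_r^sM}g(s)\,ds=O(r^{d-1})$, which settles the case $i=0$. If $i\ge1$, then $f_1:=f'/M=f-g/M$ has at most polynomial growth and satisfies $f_1'=Mf_1-(g/M)'$, with $(g/M)'\in\cS^{d-2}_{i-1}$. By induction, $f_1\in\cS^{d-3}_{i-1}$. Hence $f'=Mf_1\in\cS^{d-2}_{i-1}$.
\end{proof}

\end{document}
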